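# The sharp modulus of continuity for the two-phase Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal interior modulus of continuity of the temperature in the two-phase Stefan problem with diffusion of $p$-Laplace type, for $1<p\le n$. For the classical problem with $n\ge3$ it is $|\log r|^{-2/(n-2)}$. For $\frac{2n}{n+1}<p<n$ the exponent is $\frac{n(p-2)+p}{n-p}$. The modulus is $\exp(-c|\log r|^{1/2})$ at $p=n$ and $1/\log|\log r|$ at $p=\frac{2n}{n+1}$. For smaller $p$, bounded solutions can be discontinuous.

## 1. Introduction

Let $n\ge2$, $p>1$, $\ell>0$, $\Lambda\ge1$, and $\beta(s)=s+\ell H(s)$, where $H$ is the Heaviside graph. A bounded function $u$ with $Du\in L^p$ is a *weak solution* of the Stefan problem if there are measurable $e\in\beta(u)$ and $\mathbf a$ such that
$$\partial_te=\operatorname{div}\mathbf a\ \text{ in distributions},\qquad \mathbf a\cdot Du\ge\Lambda^{-1}|Du|^p,\qquad|\mathbf a|\le\Lambda|Du|^{p-1}.\tag{1}$$
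The *model equation* has $\mathbf a=|Du|^{p-2}Du$. Different specific heats in the two phases are covered by a bi-Lipschitz change of $u$. Put
$$Q_r=B_r\times(-r^p,0),\qquad p_*=\frac{2n}{n+1},\qquad\lambda=n(p-2)+p,$$
so that $\lambda$ has the sign of $p-p_*$.

### Previous results

For the one-phase problem for the heat equation, Caffarelli and Friedman [CF] obtained the modulus $|\log r|^{-\sigma}$ for every $\sigma<2/(n-2)$, when $n\ge3$. Continuity in the two-phase problem with $p=2$ is due to [CE, D, S, Z]. The best two-phase moduli known to me are the following.

| Range | Modulus | Source |
|---|---|---|
| $p>n$ | Hölder | Gianazza–Liao–Urbano [GLU] |
| $p=n$ | $\exp(-c\lvert\log r\rvert^{1/n})$ | Liao [L2] for $n=2$; [GLU] for $n\ge3$ |
| $2\le p<n$ | $\lvert\log r\rvert^{-p/(n+p)}$ | Baroni–Kuusi–Urbano [BKU] |
| $p_*<p<2$ | $\lvert\log r\rvert^{-\lambda/(4(n+p))}$ for monotone operators; a triple logarithm in general | Liao [L1] |
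| $p\le p_*$ | continuity unknown | |

The modulus of [BKU] was conjectured there to be optimal. The paper [GLU] improved it for $p\ge n$, but not for $p<n$. For $p=2$, the melting rates of radial solutions are known [HV, KW].

### New results

Define
$$\omega(r)=\begin{cases}1/\log|\log r|,&p=p_*,\\ |\log r|^{-\lambda/(n-p)},&p_*<p<n,\\ \exp(-c|\log r|^{1/2}),&p=n,\\ r^c,&p>n.\end{cases}$$

**Theorem 1.** *Let $p\ge p_*$, and let $u$ be a weak solution in $Q_1$ with $|u|\le M$. Then $\operatorname{ess\,osc}_{Q_r}u\le C\omega(r)$ for $0<r<1/20$, where $C,c>0$ depend only on $n,p,\Lambda,\ell,M$.*

**Theorem 2.** *Let $p_*\le p\le n$. The model equation has a bounded nonnegative weak solution near the origin with $u(0,0)=0$ and $u(x,0)\ge C^{-1}\omega(|x|)$ for all small $x\ne0$. When $p=n$, the constant $c$ in $\omega$ is replaced by a larger one.*

**Theorem 3.** *Let $1<p<p_*$. The model equation has a bounded weak solution with no continuous representative.*

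For the classical problem in $\mathbb R^3$, the exponent improves from $2/5$ to $2$, which is optimal. Theorem 1 improves the known modulus whenever $p_*\le p\le n$, except for $p=n=2$. It needs neither an approximation hypothesis nor a time derivative of $u$. For $p=2$, Theorem 2 agrees with the rates in [HV, KW]; its new content is the case $p\neq2$. We do not determine the best constant $c$ for $p\ge n$.

### Method

Karakhanyan [K] studies the continuous casting equation $\Delta_pu=\partial_z\beta(u)$, which describes travelling waves of the model equation. There the enthalpy enters an *elliptic* energy estimate only through its supremum. The phase-change term is then discarded by its sign, and a Harnack-type inequality turns integral bounds into pointwise ones.

Following [K], we treat the enthalpy as a bounded datum. At each step of a De Giorgi iteration we pay for the enthalpy, through its supremum, on one well-chosen time slice. On that slice the sharp elliptic Sobolev inequality is available (Lemma 5).

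The use of a truncated supersolution with the weak Harnack inequality follows [BKU]. Time slices and capacity were used, in a different way, in [L2, GLU].

## 2. Preliminaries

Constants $c,C$ depend only on $n,p,\Lambda$ unless stated otherwise. We write $\kappa=1/n$, and $K_\rho(y)$ is the cube of centre $y$ and half-side $\rho$.

For $L\ge2$, let $\mathcal S(L)$ be the class of functions $0\le w\le1$ satisfying (1) with $e\in w+\nu H(w-b)$, for some $b\in\mathbb R$ and $0\le\nu\le L$. The class is invariant under $w\mapsto1-w$. When estimating oscillations we may therefore **assume $b\ge1/2$**.

### 2.1 Energy inequalities

For Lipschitz nondecreasing $f$, set $\Phi_f(e)=\int_0^wf+f(b)(e-w)$. This is a convex function of $e$ with derivative $f(w)$. Hence
$$\Phi_f(e(t))-\Phi_f(e(t\mp h))\le f(w(t))\,\big(e(t)-e(t\mp h)\big).$$
Multiply by a nonnegative test function, use the equation, divide by $h$ and let $h\to0$. The two signs together give
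$$\partial_t\Phi_f(e)=\operatorname{div}(f(w)\mathbf a)-f'(w)\,\mathbf a\cdot Dw.\tag{2}$$

Take the representative of $e$ that is weakly* continuous in time, and a cutoff $\varphi(x)\ge0$. Then $\int\Phi_f(e(t))\varphi$ equals, at every $t$, the absolutely continuous function given by (2). Indeed, "$\le$" is weak lower semicontinuity. For "$\ge$", average
$$\Phi_f(e(t))\ge\Phi_f(e(s))+f(w(s))(e(t)-e(s))$$
over $s\in(t-h,t)$. The last term contributes at most $\|D(f(w)\varphi)\|_{p}\|\mathbf a\|_{p'}$, with norms over that time interval, and this tends to $0$.

For $f(w)=w$ we have $\Phi_f(e')-\Phi_f(e)-w(e'-e)\ge\frac12(w'-w)^2$. Thus $w$ is continuous in time with values in $L^2_{\rm loc}$, up to the top of the cylinder.

For $f=(w-k)_+$ with $0\le k\le1$, we have $0\le\Phi_f-\frac12(w-k)_+^2\le L(w-k)_+$. So (2) and Young's inequality give, for cutoffs $0\le\zeta(x)\le1$,
$$\begin{aligned}&\sup_{s<t<s'}\int(w-k)_+^2\zeta^p+\int_s^{s'}\!\!\int|D((w-k)_+\zeta)|^p\\&\qquad\le CL\,|\{w(\cdot,s)>k\}\cap\operatorname{supp}\zeta|+C\int_s^{s'}\!\!\int(w-k)_+^p|D\zeta|^p.\end{aligned}\tag{3}$$

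A *supersolution* will mean a bounded function $z\ge0$, continuous in time in $L^2_{\rm loc}$, with $Dz\in L^p$ and $\partial_tz\ge\operatorname{div}\mathbf a$, where $\mathbf a$ satisfies the bounds in (1) relative to $Dz$. Apply (2) with $-f=\min\{(\frac12-w)_+/\epsilon,1\}$, which vanishes at $b$, and let $\epsilon\to0$. This shows that
$$z=\min(w,\tfrac12)$$
is a supersolution.

Any supersolution can be tested with $g(z)\zeta^m$, where $g>0$, $g'<0$ and $m\ge p$. With $G'=g$, this gives
$$\frac d{dt}\int G(z)\zeta^m\ge\frac1{2\Lambda}\int|g'||Dz|^p\zeta^m-C_m\int g^p|g'|^{1-p}\zeta^{m-p}|D\zeta|^p.\tag{4}$$

### 2.2 Elliptic inequalities

For $v\in W_0^{1,p}(B_1)$,
$$\|v\|_{p/(1-\kappa)}^p\le C\int|Dv|^p.\tag{5}$$
Moreover, for $X>0$ and $0<\theta\le1$,
$$\int|Dv|^p\le\theta X\quad\Longrightarrow\quad|\{v\ge1\}|\le\theta^{1+\kappa}\Psi(X).\tag{6}$$
Here $\Psi(X)=\infty$ when $X$ exceeds a small constant, and otherwise
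$$\Psi(X)=CX^{n/(n-p)}\ \ (p<n),\qquad C\exp(-cX^{-1/(n-1)})\ \ (p=n),\qquad0\ \ (p>n).$$
These are the inequalities of Sobolev, Trudinger and Morrey. For $p=n$, use $st\ge(s+t)/2$ for $s,t\ge1$ to separate $\theta$ from $X$.

### 2.3 Quoted results

Let $R_0=100\sqrt n$. We use the following facts about supersolutions.

**(WH) Weak Harnack inequality** ([Ku] and [DGV, Ch. 5, §7] for $p>2$; [GLL, Prop. 3.1] for $p_*<p<2$). *Let $p>p_*$, $p\ne2$. There are $\tau_0,\eta_0>0$ with the following property. Let $m>0$ be the mean of $z(\cdot,s)$ over $K_1$, and let $d=\tau_0m^{2-p}$. If $B_{R_0}\times[s,s+d]$ lies in the domain, then $z\ge\eta_0m$ on $K_1\times(s+\frac34d,s+d)$.*

For $p=2$, Aronson's interior lower bound for the Green function [A] gives the same conclusion for all $d$ in any fixed compact subinterval of $(0,\infty)$.

**(EP) Expansion of positivity** [DGV, Ch. 4, Prop. 5.1]. *Let $1<p<2$. There are $\delta_0,\eta_0,\varepsilon\in(0,1)$ with the following property. Suppose $z(\cdot,s)\ge k$ on at least half of $K_\rho(y)$, and let $d=\delta_0k^{2-p}\rho^p$. If $K_{16\rho}(y)\times[s,s+d]$ lies in the domain, then $z\ge\eta_0k$ on $K_{2\rho}(y)\times(s+(1-\varepsilon)d,s+d)$.*

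The paper [GLL] assumes a monotone operator, and [A] a linear one. This is no restriction. Where $\xi=Dz\ne0$, put
$$\mathsf M=I-\frac{\xi\otimes\xi}{|\xi|^2}+(\mathbf a\cdot\xi)^{2/p-2}\,\mathbf a\otimes\mathbf a,$$
and put $\mathsf M=I$ elsewhere. This matrix is symmetric, bounded and uniformly positive definite, and $\mathbf a=(\mathsf M\xi\cdot\xi)^{(p-2)/2}\mathsf M\xi$. The resulting operator is monotone, and it is linear if $p=2$.

The results may be used up to the top of a cylinder, because a supersolution can be continued for all later times by solving $z_t=\Delta_pz$ with zero lateral data.

## 3. Two iteration lemmas

The first lemma is standard. It fixes the constant $\tau$.

**Lemma 4.** *There is $\tau\in(0,\frac14)$, independent of $L$, with the following property. Let $w\in\mathcal S(L)$, $0<d\le1$ and $-8\tau d^{2-p}\le s<0$. If $w(\cdot,s)\le1-d$ on $B_{1/4}$, then $w\le1-d/2$ on $B_{1/8}\times(s,0)$.*

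*Proof.* Put $k_j=1-d/2-2^{-j-1}d$, $r_j=\frac18+2^{-j-3}$, and
$$A_j(t)=\{w(\cdot,t)>k_j\}\cap B_{r_j},\qquad Y_j=d^{p-2}\int_s^0|A_j|\,dt.$$
Use (3) at level $k_j$ with a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. The term containing $L$ vanishes, so the right side is at most $C2^{jp}d^2Y_j$. With (5) we get
$$\sup_t|A_{j+1}|\le C^{j+1}Y_j,\qquad d^{p-2}\int_s^0|A_{j+1}|^{1-\kappa}dt\le C^{j+1}Y_j.$$
Thus $Y_{j+1}\le C^{j+1}Y_j^{1+\kappa}$. Since $Y_0\le C\tau$, we have $Y_j\to0$ for small $\tau$. ∎

For $T>0$ define
$$\mathcal E(z,T)=\sup_{-3T<t<-T}\int_{B_{1/2}}z+\int_{-3T}^{-T}\!\!\int_{B_{1/2}}(|Dz|^p+z^p).$$

**Lemma 5 (melting lemma).** *There are $\epsilon_0,C_*>0$, independent of $L$ and $T$, with the following property. Let $w\in\mathcal S(L)$ in $B_1\times(-4T,0)$ and $z=\min(w,\frac12)$. Suppose*
$$\mathcal E(z,T)\le E\le\epsilon_0,\qquad L\,\Psi(C_*E/T)\le\epsilon_0E.$$
*Then $w\le\frac34$ on $B_{1/4}\times(-2T,-T)$.*

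*Proof.* Let $r_j=\frac14+2^{-j-2}$. Let $\zeta_j$ be a cutoff supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|D\zeta_j|\le C2^j$. Put $v_0=z$, and for $j\ge1$ put
$$k_j=\tfrac34-2^{-j-1},\qquad v_j=(w-k_j)_+,\qquad A_j(t)=\{w(\cdot,t)>k_j\}\cap B_{r_j}.$$
For every $j\ge0$ we have $v_j\zeta_j\ge2^{-j-2}$ on $A_{j+1}(t)$.

Start with $s_0=-3T$. Given $s_j$, set
$$E_j=\sup_{s_j<t<-T}\int v_j^2\zeta_j^p+\int_{s_j}^{-T}\!\!\int|D(v_j\zeta_j)|^p,$$
and choose $s_{j+1}\in(s_j,s_j+2^{-j-1}T)$ with
$$\int|D(v_j\zeta_j)(\cdot,s_{j+1})|^p\le2^{j+2}E_j/T.\tag{7}$$
All $s_j$ are less than $-2T$, and $E_0\le C_0E$.

We have $|A_{j+1}(t)|\le4^{j+2}E_j$ on $(s_j,-T)$. By (5), also $\int_{s_j}^{-T}|A_{j+1}|^{1-\kappa}dt\le C2^{jp}E_j$. With $B=4^{p+1}$, inequality (3) started at $s_{j+1}$ therefore gives
$$E_{j+1}\le CL\,|A_{j+1}(s_{j+1})|+CB^jE_j^{1+\kappa}.\tag{8}$$

Let $P=B^{n+1}$, so that $(B/P)^{1+\kappa}=1/P$, and let $C_*=BC_0$. Suppose $E_j\le C_0EP^{-j}$. By (7), we may apply (6) to $2^{j+2}v_j\zeta_j(\cdot,s_{j+1})$ with $X=C_*E/T$ and $\theta=(B/P)^j$. This gives
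$$|A_{j+1}(s_{j+1})|\le P^{-j}\Psi(C_*E/T).$$
Then (8) yields
$$E_{j+1}\le CP^{-j}(\epsilon_0+\epsilon_0^\kappa)E\le C_0EP^{-j-1}$$
for small $\epsilon_0$. Hence $E_j\to0$, which proves the lemma. ∎

## 4. Proof of Theorem 1 for $p>p_*$

The next estimate is of Boccardo–Gallouët type; compare [Ku, GLL].

**Lemma 6.** *Let $0<\delta\le1$ and $T=\tau\delta^{2-p}$. Let $z\le1$ be a supersolution with $\int_{B_1}z(\cdot,t)\le K\delta$ for $-3T<t<-T$. Then $\mathcal E(z,T)\le C(K)\delta$.*

*Proof.* The function $v(x,t)=1+z(x,\delta^{2-p}t)/\delta$ is a supersolution on a time interval of length $2\tau$, and $\int_{B_1}v\le C$. Put
$$\epsilon=\min\{\kappa/p,(p-1)/2\},\qquad\mu=p-1-\epsilon,\qquad m=p(\mu+\kappa)/\kappa.$$
Let $\zeta$ be a cutoff between $B_{3/4}$ and $B_1$, and let $F=v^{\mu/p}\zeta^{m/p}$. From (4) with $g=v^{-\epsilon}$,
$$\iint|DF|^p\le C+C\iint v^\mu\zeta^{m-p}.$$
Hölder's inequality and (5) give $\int F^pv^\kappa\le C\int|DF|^p$ on each slice. Hence
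$$\iint v^{\mu+\kappa}\zeta^m\le C+C\iint(v^{\mu+\kappa}\zeta^m)^{\mu/(\mu+\kappa)}.$$
By Young's inequality, $\iint_{B_{3/4}}v^{\mu+\kappa}\le C$.

Now use (4) with $g=v^{-\epsilon}+2-\delta v\in(0,3]$ and a cutoff between $B_{1/2}$ and $B_{3/4}$. Since $|g'|=\delta+\epsilon v^{-1-\epsilon}$ and $(1+\epsilon)(p-1)\le\mu+\kappa$,
$$\delta\iint_{B_{1/2}}|Dv|^p\le C+C\iint_{B_{3/4}}v^{(1+\epsilon)(p-1)}\le C.$$
In the original variables this says $\iint_{B_{1/2}}|Dz|^p\le C\delta$. Poincaré's inequality then gives $\iint_{B_{1/2}}z^p\le C\delta+CT\delta^p\le C\delta$. ∎

For a small constant $\bar c$, define
$$\delta(L)=\bar cL^{-(n-p)/\lambda}\ \ (p<n),\qquad\bar c/\log L\ \ (p=n),\qquad\bar c\ \ (p>n).$$

**Proposition 7.** *Let $p>p_*$. There are $\bar c,\eta\in(0,\frac18)$ with the following property. Put $\delta=\delta(L)$ and $T=\tau\delta^{2-p}$. If $w\in\mathcal S(L)$ in $B_{R_0}\times(-4T,0)$, then*
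$$\operatorname{ess\,osc}_{B_{1/8}\times(-T/4,0)}w\le1-\eta\delta.$$

*Proof.* Let $z=\min(w,\frac12)$. For $s\in(-3T,-T)$, define $m_s$ by $\tau_0m_s^{2-p}=|s|$ if $p\ne2$, and put $m_s=\delta$ if $p=2$. Then $c\delta\le m_s\le C\delta$.

Suppose that for some $s$ the mean of $z(\cdot,s)$ over $K_1$ is at least $m_s$. Apply (WH) to a truncation $\min(z,k)$ whose mean is exactly $m_s$. We obtain $w\ge c\delta$ on $K_1\times(-T/4,0)$, as required.

Otherwise Lemma 6 gives $\mathcal E(z,T)\le E:=C\delta$, and $E/T=C\delta^{p-1}$. If $p<n$, then
$$\frac{L\Psi(C_*E/T)}{E}\le CL\,\delta^{\frac{n(p-1)}{n-p}-1}=CL\,\delta^{\frac{\lambda}{n-p}}=C\bar c^{\frac\lambda{n-p}}.$$
If $p=n$, this ratio is at most $CL\delta^{-1}\exp(-c/\delta)$. If $p>n$, it vanishes. So Lemma 5 applies for small $\bar c$, uniformly in $L\ge2$.

Lemma 4 with $d=\delta\le\frac14$ now gives $w\le1-\delta/2$ on $B_{1/8}\times(-T,0)$. ∎

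**Iteration.** Here constants may also depend on $\ell$ and $M$. Put $d_0=\max(1,2M)$ and $L_0=\max(2,\ell)$, and define
$$L_j=L_0d_0/d_j,\qquad\delta_j=\delta(L_j),\qquad d_{j+1}=(1-\eta\delta_j)d_j.$$
With $r_j=\theta^{j+1}$, let
$$\mathcal Q_j=B_{R_0r_j}\times\big(-4\tau(\delta_jd_j)^{2-p}r_j^p,0\big).$$
If $\operatorname{ess\,osc}_{\mathcal Q_j}u\le d_j$, then
$$w=d_j^{-1}\big(u(r_jx,d_j^{2-p}r_j^pt)-\operatorname{ess\,inf}_{\mathcal Q_j}u\big)\in\mathcal S(L_j).$$

The ratios $\delta_{j+1}d_{j+1}/(\delta_jd_j)$ lie in $[c,1]$. So for a fixed small $\theta$ we have $\mathcal Q_0\subset Q_1$, and $\mathcal Q_{j+1}$ lies in the cylinder where Proposition 7 reduces the oscillation. By induction, $\operatorname{ess\,osc}_{\mathcal Q_j}u\le d_j$ for all $j$. Also $\mathcal Q_j\supset Q_{\theta_1^{j+1}}$ for some $\theta_1>0$.

Finally, $L_{j+1}\ge L_j(1+\eta\delta_j)$. In the three cases, respectively, the quantities
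$$L_j^{(n-p)/\lambda},\qquad(\log L_j)^2,\qquad\log L_j$$
increase by at least a fixed constant at each step. Taking $j$ comparable to $|\log r|$ proves Theorem 1 for $p>p_*$. ∎

## 5. Proof of Theorem 1 for $p=p_*$

Here (WH) is unavailable. We replace it by two lemmas. Note that
$$\frac{p-1}{2-p}=\frac{n-p}p=\frac{n-1}2,\qquad p+n(p-1)=n.$$

**Lemma 8.** *Let $p=p_*$, $J\ge1$ and $R=\exp J$. If $z\le1$ is a supersolution in $B_{2R}\times(-1,0)$, then*
$$\mathcal E(z,\tau)\le C\int_{B_R}z(\cdot,t)+CJ^{-(n-1)/2}\qquad\text{for }-\tau<t<0.$$

*Proof.* Fix $\epsilon>0$ with $\vartheta=(1+\epsilon)(p-1)<1$, and let $m=p/(1-\vartheta)$. Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and put
$$h=J^{-1/(2-p)}\langle x\rangle^{-n},\qquad v=1+\frac zh,\qquad\zeta=\min\Big\{1,\Big(1-\frac{\log|x|}J\Big)_+\Big\}.$$
Then
$$J^{-1}\langle x\rangle^{-p}h^{p-1}=h,\qquad\int_{B_R}h\le CJ^{-(n-1)/2}.\tag{9}$$

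Let $g(x,z)=2-z+J^{-1}v^{-\epsilon}\in[1,3]$. We have
$$-g_z=1+\frac{\epsilon}{Jh\,v^{1+\epsilon}},\qquad|g_x|+|D\zeta|\le\frac C{J\langle x\rangle}.$$
Set $Y(t)=\int\zeta^m\int_0^{z}g(x,s)\,ds\,dx$, which is comparable to $\int z\zeta^m$. Test with $g\zeta^m$, and use Young's inequality and (9):
$$\begin{aligned}Y'&\ge\frac1\Lambda\int|g_z||Dz|^p\zeta^m-\frac CJ\int|Dz|^{p-1}\langle x\rangle^{-1}\zeta^{m-1}\\&\ge\frac1\Lambda\int|Dz|^p\zeta^m-C\int_{B_R}h\,v^\vartheta\zeta^{m-p}.\end{aligned}$$
Since $v^\vartheta\zeta^{m-p}=(v\zeta^m)^\vartheta\le2+z\zeta^m/h$, it follows that
$$Y'+CY\ge\Lambda^{-1}\int_{B_1}|Dz|^p-CJ^{-(n-1)/2}.$$
Integrate this inequality up to time $t$, and use $z^p\le z$. ∎

**Lemma 9.** *Let $1<p<2$ and let $\alpha>0$ be sufficiently small. Let $z\le1$ be a supersolution in $B_{R_0}\times(-\alpha,0]$ with $\int_{B_1}z(\cdot,t)\ge\alpha$ for all $t$. Then $z\ge\alpha^C$ on $B_1\times(-\alpha^C,0)$.*

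*Proof.* Let $\gamma=(3-p)/2$, let $\zeta$ be a cutoff between $B_1$ and $B_2$, and put
$$Y(t)=\int z^\gamma\zeta^p,\qquad I(t)=\int_{\{z>0\}}z^{\gamma-2}|Dz|^p\zeta^p.$$
Then $\alpha\le Y\le C$. Use (4) with $g=(z+\epsilon)^{\gamma-1}$ and let $\epsilon\to0$. Since $\gamma+p-2>0$, we get $Y'\ge cI-C$.

For $-\alpha^9<t<0$ and dyadic $k\in[\alpha^4,1]$, define $\rho=\rho(k,t)$ by $\delta_0k^{2-p}\rho^p=|t|$. Then $|t|\le\rho\le\alpha^2$. Call $t$ *good* if, for some such $k$, we have $z(\cdot,t)\ge k$ on at least half of some cube $K_\rho(y)$ meeting $B_2$.

Suppose $t$ is not good. On each such cube $K$, Poincaré's inequality applied to $\min\{(z-k)_+,k\}$ gives
$$k^\gamma|\{z\ge2k\}\cap K|\le C|t|\int_{K\cap\{k<z<2k\}}z^{\gamma-2}|Dz|^p.$$
On cubes meeting $\{\zeta\ge\alpha\}$ we have $\sup\zeta\le2\inf\zeta$. Sum over a grid of these cubes with weight $\zeta^p$, and then over $k$. The sets $\{\zeta<\alpha\}$ and $\{z<4\alpha^4\}$ contribute at most $C\alpha^p$ to $Y$. Therefore
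$$Y\le C\alpha^p+C|t|I.$$

If no time in $(-\alpha^9,-\alpha^N)$ were good, we would have $Y'\ge cY/|t|$ on that interval. For a large fixed $N$ this contradicts $\alpha\le Y\le C$. So there is a good time, with $k\ge\alpha^4$ and $\rho\ge\alpha^N$.

By (EP), $z\ge\eta_0k$ on $K_{2\rho}(y)\times(-\varepsilon\delta_0k^{2-p}\rho^p,0)$. Fix $\eta_1\le\eta_0$ with $2^p\eta_1^{2-p}<\varepsilon$. We can apply (EP) again with $(\eta_1k,2\rho)$ in place of $(k,\rho)$, again ending at time $0$. After at most $C|\log\alpha|$ repetitions the cube covers $B_1$. The level and the length of the time interval are then at least $\alpha^C$. ∎

**Proposition 10.** *Let $p=p_*$ and let $w\in\mathcal S(L)$ in $Q_1$. Then $\operatorname{ess\,osc}_{Q_\rho}w\le1-\rho$ for $\rho=\exp(-CL)$.*

*Proof.* Let $J=C'L$ and $R=\exp J$. After a dilation, we may assume that $w$ is defined in $Q_{R_0R}$. Let $z=\min(w,\frac12)$. For small $c$, the number $E=cL^{-(n-1)/2}$ satisfies the smallness conditions of Lemma 5 with $T=\tau$.

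If $\mathcal E(z,\tau)\le E$, then Lemma 5, followed by Lemma 4 with $d=\frac14$, gives $w\le\frac78$ on $B_{1/8}\times(-\tau,0)$.

Otherwise, for large $C'$, Lemma 8 gives $\int_{B_R}z(\cdot,t)\ge cE$ on $(-\tau,0)$. Apply Lemma 9 to $z(Rx,R^pt)$ with $\alpha=\exp(-C''L)$.

In either case, undoing the dilation proves the claim. ∎

**Iteration.** Define $d_0$ and $L_j$ as in Section 4, now with
$$\rho_j=\exp(-CL_j),\qquad d_{j+1}=(1-\rho_j)d_j,\qquad r_{j+1}=\rho_jr_j,$$
where $r_0$ is small. By induction, the oscillation of $u$ on $B_{r_j}\times(-d_j^{2-p}r_j^p,0)$ is at most $d_j$. This cylinder contains $Q_{r_j'}$, where $r_j'=r_j/L_j$.

Since $L_j+\rho_j\le L_{j+1}\le2L_j$, we have $\exp(CL_{j+1})\ge\exp(CL_j)+1$. Hence $j\le\exp(CL_j)$, and
$$|\log r_j'|\le C(j+1)L_j\le\exp(C'L_j).$$
If $r_{j+1}'<r\le r_j'$, then $\log|\log r|\le2C'L_j$, so $d_j\le C/\log|\log r|$. This completes the proof of Theorem 1. ∎

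## 6. Proof of Theorem 2

By scaling, take $\ell=1$. Put $q=(n-p)/(p-1)$, so that
$$n-q=p+q(p-2)=\lambda/(p-1).$$

### Step 1. A melting ball

In $B_1$, let $u^0=(2|x|-1)_+$ and $e^0=u^0+\chi_{\{u^0>0\}}$. For a time step $\epsilon$, let $u^j$ minimize
$$\int_{B_1}\Big(\frac\epsilon p|Dv|^p+\frac{v^2}2+v_+-e^{j-1}v\Big)$$
among functions with boundary value $1$. The minimizer is unique, hence radial, and $e^j:=e^{j-1}+\epsilon\Delta_pu^j\in\beta(u^j)$.

We have $\Delta_pu^0\ge0$. If $\Delta_pu^{j-1}\ge0$, testing with $(u^{j-1}-u^j)_+$ and $(u^j-1)_+$ gives $u^{j-1}\le u^j\le1$. So $e^j\ge e^{j-1}$ where $u^j>0$. The flux $G^j=r^{n-1}|u^j_r|^{p-2}u_r^j$ is Lipschitz in $r=|x|$. It vanishes almost everywhere on $\{u^j=0\}$, and hence so does its derivative. Thus $\Delta_pu^j\ge0$.

It follows that $G^j$ is nonnegative and nondecreasing in $r$. Since $u^j\ge u^0$ with equality at $r=1$, also $G^j\le2^{p-1}$. Testing with $u^j-u^{j-1}$ shows that $\int|Du^j|^p$ is nonincreasing.

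Let $\epsilon\to0$. By Helly's theorem, a subsequence of the interpolants converges for every $t$, locally uniformly in $r>0$. The fluxes, being monotone and bounded, converge in $L^1$. The limit is a weak solution $0\le u\le1$ of the model equation, nondecreasing in $r$ and $t$, with $u(1,t)=1$. Its flux $G=r^{n-1}u_r^{p-1}\le2^{p-1}$ is nondecreasing in $r$; we take it right-continuous. Moreover,
$$\int_0^r(e(\rho,t)-e^0(\rho))\rho^{n-1}d\rho=\int_0^tG(r,t')\,dt'.\tag{10}$$
By Theorem 1, $u$ is continuous.

Let $s(t)=\inf\{r:u(r,t)>0\}$. By (10), $e=0$ for $r<s(t)$, while $e\ge1$ for $r>s(t)$. So for $t<t'$ and $0<\sigma\le s(t)$,
$$\sigma^n-s(t')^n\le n\int_t^{t'}G(\sigma,\cdot).\tag{11}$$
In particular, $s$ is continuous.

By (10), $G(1^-,\cdot)$ is integrable on $(0,\infty)$. Hence $u(r,t)\to1$ as $t\to\infty$ for every $r>0$. The uniform modulus of Theorem 1 then forces $s$ to vanish in finite time.

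Translate the first zero of $s$ to $t=0$. Then $u(0,0)=0$. Fix $t_0\in[-1,0)$ after the initial time, and put $t_j=2^{-j}t_0$.

Suppose $t_j<t'\le0$, $0<\sigma\le s(t_j)$ and $s(t')\le2^{-1/p}\sigma$. By (11), $G(\sigma,t)\ge c\sigma^n/|t_j|$ at some $t\in(t_j,t')$. Monotonicity of $G$ in $r$ and of $u$ in $t$ gives
$$u(\rho,t')\ge c_0\Big(\frac{\sigma^n}{|t_j|}\Big)^{\frac1{p-1}}\int_\sigma^\rho r^{-q-1}dr\qquad(\sigma<\rho\le1).\tag{12}$$

### Step 2. A barrier

Let $y_0>0$ be small. Put
$$\gamma=n-q\ \ (p_*<p<n),\qquad\gamma=1\ \ (p=n),\qquad\gamma=1/|\log y_0|\ \ (p=p_*).$$
Let $\Gamma(y)=1+y^\gamma$ for $y\le1$ and $\Gamma(y)=2(2-y)_+$ for $y\ge1$. Define
$$W(y)=\int_y^\infty\big(\Gamma(r)r^{1-n}\big)^{1/(p-1)}dr.$$
Then $W=0$ for $y\ge2$, and $|W'|$ is comparable to $y^{-q-1}$ on $(0,1]$. As a radial function, $W$ satisfies $-\Delta_pW=y^{1-n}\Gamma'$, which equals $\gamma y^{\gamma-n}$ on $(0,1)$. Consequently,
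$$-\Delta_pW\ge c_1\gamma\,(W+y|W'|)-C_1.\tag{13}$$
This holds for all $y>0$ if $p>p_*$. If $p=p_*$, it holds for $y\ge y_0$, where $y^\gamma\ge\exp(-1)$. The constants do not depend on $y_0$. Put $C_2=C_1/c_1$.

Given a large integer $N$, we will choose smooth positive functions $h,k,\varrho$ on $[t_0,t_{N+1}]$ and radii $\sigma_0,\dots,\sigma_N$. With $R=(c_1\gamma h^{p-2}|t|)^{1/p}$, they will satisfy:

- **(a)** $|t||h'|\le h$, $\ |t||R'|\le R$, $\ |t|k'\le-C_2h/\gamma$, and $k\le1$.
- **(b)** $\varrho$ is decreasing, $\varrho<\min(1,R)$, and $k\le hW(\varrho/R)$. If $p=p_*$, then $\varrho=y_0R$.
- **(c)** $\sigma_0\le s(t_0)$, $\ \sigma_{j+1}\le2^{-1/p}\sigma_j$, and $\sigma_j<\varrho(t_{j+1})$. The right side of (12), with $\sigma=\sigma_j$ and $\rho=\varrho(t_{j+1})$, is at least $k(t_{j+1})$.
- **(d)** $2R(t_N)\le2^{-N/(2p)}$.

We claim that these conditions imply
$$u(2^{-N/(2p)},0)\ge k(t_{N+1}).\tag{14}$$

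If $s(t_N)\ge\sigma_N$, this follows from (12) with $t'=0$.

Otherwise, let $j<N$ be the last index with $s(t_j)\ge\sigma_j$. By (12) and (c), $u(\cdot,t_{j+1})\ge k(t_{j+1})$ for $|x|\ge\varrho(t_{j+1})$. For $j<i<N$ and $t\in[t_i,t_{i+1}]$ we have $s(t)<\sigma_i<\varrho(t)$. Therefore $u_t=\Delta_pu$ in
$$D=\{\varrho(t)<|x|<1,\ t_{j+1}<t<t_N\}.$$
Let $\psi=k(t)-h(t)W(y)$, where $y=|x|/R(t)$. By (a) and (13),
$$|t|\psi_t\le-\frac{C_2h}\gamma+h(W+y|W'|)\le\frac h{c_1\gamma}(-\Delta_pW)=|t|\Delta_p\psi.$$
Also $\psi\le u$ on the parabolic boundary of $D$: on the inner boundary $\psi\le0$, and elsewhere $\psi\le k\le u$. Testing with $(\psi-u-\epsilon)_+$ gives $\psi\le u$ in $D$. Hence $u(2R(t_N),t_N)\ge k(t_N)$, and (14) follows.

### Step 3. Parameters for $p_*\le p<n$

Put
$$a=c_1\gamma y_0^{n-q},\qquad h=ay_0^q,\qquad\varrho=y_0R=(a^{p-1}|t|)^{1/p},\qquad\sigma_j=\varrho(t_j)/4.$$
Both $hW(y_0)$ and the right side of (12) in (c) are at least $c_2a$, for some fixed $c_2>0$. Set
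$$k(t)=c_2a-C_2\gamma^{-1}h\log(t_0/t),$$
and choose $y_0$ so that $N=\frac{c_2}{2C_2}\gamma y_0^{-q}$.

For large $N$, the number $a$ is small, $k(t_{N+1})\ge c_2a/2$, and $1/y_0$ is bounded by a power of $N$. So (a)–(d) hold.

If $p>p_*$, then $a$ is comparable to $N^{-(n-q)/q}=N^{-\lambda/(n-p)}$. If $p=p_*$, then $a$ is comparable to $1/\log N$.

### Step 4. Parameters for $p=n$

For a large constant $K$, put
$$\xi=K^2+\log(t_0/t),\qquad h=\exp(-K\sqrt\xi),$$
$$\varrho=(h^{n-3/2}|t|)^{1/n},\qquad\sigma_j=(h(t_j)^{n-1}|t_j|)^{1/n}.$$
Then $|t||h'|\le h/2$ and $|t||R'|\le R$. The ratios $R/\varrho$ and $\varrho(t_{j+1})/\sigma_j$ are comparable to $h^{-1/(2n)}$. Hence the inequalities for $k$ in (b) and (c) hold with
$$k=c_2h\log(1/h),$$
where $c_2$ is independent of large $K$.

Moreover, $|t|k'\le-c_2K^2h/4$. So (a)–(d) hold for a fixed large $K$ and all large $N$, and $k(t_{N+1})\ge\exp(-C\sqrt N)$.

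In every case, (14) and monotonicity in $r$ prove Theorem 2. ∎

## 7. Proof of Theorem 3

Take $\ell=1$. Since $\lambda<0$, the number $\sigma=p/(2-p)$ is less than $n$. Define
$$u(x,t)=\big(k-\phi(t)|x|^{-\sigma}\big)_+,\qquad k=\frac{n-\sigma}\sigma,\qquad\phi(t)=\big(|\lambda|\sigma^{p-1}(-t)_+\big)^{\frac1{2-p}},$$
and let $e=u+\chi_{\{u>0\}}$. The function $\phi(t)|x|^{-\sigma}$ is the classical singular separable solution of the $p$-Laplace evolution equation.

We have $0\le u\le k$ and $|Du|\le\sigma k/|x|$. Since $p<n$, it follows that $Du\in L^p_{\rm loc}$.

For $t<0$, the set $\{u>0\}$ is $\{|x|>s(t)\}$, where $s^\sigma=\phi/k$. In that set,
$$\mathbf a=|Du|^{p-2}Du=(\sigma\phi)^{p-1}|x|^{-\sigma}x.$$
Since $-\phi'=(n-\sigma)(\sigma\phi)^{p-1}$, we get $u_t=\operatorname{div}\mathbf a$ there. On the interface,
$$-s'=(n-\sigma)(\sigma\phi)^{p-2}s=\sigma k(\sigma\phi)^{p-2}s=|\mathbf a|.$$
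This is the Stefan condition. Hence $\partial_te=\operatorname{div}\mathbf a$ in distributions for $t<0$.

For $t>0$, $u$ is the constant $k$. Since $e$ is continuous in time in $L^1_{\rm loc}$, the equation also holds across $t=0$.

Every neighbourhood of the origin contains an open set where $u=0$ and an open set where $u=k$. Thus $u$ has no continuous representative. ∎

## References

- **[A]** D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
- **[BKU]** P. Baroni, T. Kuusi, J. M. Urbano, A quantitative modulus of continuity for the two-phase Stefan problem, *Arch. Ration. Mech. Anal.* 214 (2014).
- **[CE]** L. Caffarelli, L. C. Evans, Continuity of the temperature in the two-phase Stefan problem, *Arch. Ration. Mech. Anal.* 81 (1983).
- **[CF]** L. Caffarelli, A. Friedman, Continuity of the temperature in the Stefan problem, *Indiana Univ. Math. J.* 28 (1979).
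- **[D]** E. DiBenedetto, Continuity of weak solutions to certain singular parabolic equations, *Ann. Mat. Pura Appl.* 130 (1982).
- **[DGV]** E. DiBenedetto, U. Gianazza, V. Vespri, *Harnack's Inequality for Degenerate and Singular Parabolic Equations*, Springer, 2012.
- **[GLL]** U. Gianazza, N. Liao, T. Lukkari, A boundary estimate for singular parabolic diffusion equations, *NoDEA* 25 (2018); arXiv:1703.04907.
- **[GLU]** U. Gianazza, N. Liao, J. M. Urbano, Improved moduli of continuity for degenerate phase transitions, arXiv:2408.11555.
- **[HV]** M. A. Herrero, J. J. L. Velázquez, On the melting of ice balls, *SIAM J. Math. Anal.* 28 (1997).
- **[K]** A. L. Karakhanyan, Regularity for a quasilinear continuous casting problem, arXiv, December 2015.
- **[Ku]** T. Kuusi, Harnack estimates for weak supersolutions to nonlinear degenerate parabolic equations, *Ann. Sc. Norm. Super. Pisa* 7 (2008).
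- **[KW]** D. Kriventsov, G. S. Weiss, A complete classification of singularities for radial solutions of the Stefan problem, arXiv:2610.05434.
- **[L1]** N. Liao, Local continuity of weak solutions to the Stefan problem involving the singular $p$-Laplacian, arXiv:2103.00412.
- **[L2]** N. Liao, An improved modulus of continuity for the two-phase Stefan problem; quoted here as described in [GLU].
- **[S]** P. E. Sacks, Continuity of solutions of a singular parabolic equation, *Nonlinear Anal.* 7 (1983).
- **[Z]** W. P. Ziemer, Interior and boundary continuity of weak solutions of degenerate parabolic equations, *Trans. Amer. Math. Soc.* 271 (1982).
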